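\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\Dd}{\Delta_{disc}}
\newcommand{\cv}{\mathcal V}
\newcommand{\cc}{\mathcal C}
\newcommand{\cf}{\mathcal F}
\newcommand{\cp}{\mathcal P}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title[Classification of traveling waves for Hertzian chains]
{On the classification of traveling waves for generalized Hertzian chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stefanov and Kevrekidis proved that the traveling wave equation $u=\La*u^p$ of the generalized Hertzian chain has a bell-shaped solution. For $1<p\le2$, which includes the Hertz exponent $3/2$, we find all of its non-negative solutions, without assuming decay, periodicity, symmetry or smallness. They are two constants, the bell-shaped wave and a one-parameter family of symmetric single-crested periodic waves. The same holds for supersonic precompression. More generally, in any FPU chain with force $f$, a bounded wave of speed $c$ with $0<f'\le 3c^2$ on the closure of its range is constant, monotone, single-humped or single-crested periodic. The proof rests on a Sturm type theorem for the linearized advance-delay equation. For every $p>1$ we also show that a wave which enters a chain at rest must be the bell-shaped one. Finally, we verify that the classification fails for some large exponents.
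\end{abstract}

\maketitle

\section{Introduction}

Traveling waves are among the basic coherent structures of nonlinear lattices. Granular crystals, that is, chains of elastic beads in Hertzian contact, are a setting in which they are readily observed \cite{nes,coste,review}. Much of the intuition about these waves comes from long wave approximations \cite{nes,ap,jp}. There the profile solves a planar Hamiltonian ODE, and a phase portrait displays all the waves at once: a homoclinic loop encloses a family of periodic orbits. On the lattice, the profile solves an advance-delay equation with an infinite dimensional phase space. It is then not clear that multi-crested, quasi-periodic or chaotic profiles are absent.

The rigorous theory, mostly developed for Fermi-Pasta-Ulam (FPU) chains, has concentrated on existence. Solitary waves were constructed by Friesecke and Wattis \cite{fw}, and MacKay \cite{mackay} applied their theorem to beads. Using the formulation of English and Pego \cite{ep}, Stefanov and Kevrekidis \cite{sk} obtained an even, bell-shaped wave for every exponent $p>1$. Unimodal waves in convex chains were also constructed by Herrmann \cite{her}. Further existence results concern precompression \cite{sk2}, periodic waves \cite{fv,her,james}, fronts \cite{hr} and, recently, long range and planar lattices \cite{hmm,ckbr}.

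Less has been published about the set of all waves. The result closest to ours is that of Iooss \cite{iooss}, who describes the waves of small amplitude by a center manifold reduction. Solitary waves are known to be locally unique in the KdV and high energy limits \cite{fp,hm1}, and unique among unimodal profiles for a convolution model with a bilinear force \cite{hm3}. Herrmann and Matthies \cite[Section 1.3]{hm2} list as open problems both the general uniqueness question and the development of a Sturm-Liouville theory for the linearized equation.

The purpose of this paper is to prove that the planar picture is correct for the lattice itself, far from any asymptotic limit. In terms of the strains $u_n$, the model is
\begin{equation}\label{lattice}
\ddot u_n=f(u_{n+1})-2f(u_n)+f(u_{n-1}).
\end{equation}
The generalized Hertzian chain has $f(u)=[u]_+^p$ with $p>1$, and $p=3/2$ for spheres. For $p\le2$ we replace the existence theorem of \cite{sk} by a complete list of solutions. The main point is that two different bounded waves, with the same speed and integration constant, cannot meet in the $(u,u')$ plane.

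For fourth order ODEs, such a non-crossing property was established by van den Berg \cite{vdb} and used for a classification by Frank and K\"onig \cite{fk}. We deduce symmetry from it as they do. Their proofs of non-crossing use an initial value problem, which is not available here. We work instead with a class of slowly oscillating solutions, an idea familiar from delay equations with monotone feedback \cite{mps}.

The paper is organized as follows. Section 2 contains the formulation, a priori bounds and basic facts about the linearized equation. In Section 3 we state and prove the main results. Section 4 shows that restrictions of the kind we impose are necessary.

\section{Preliminaries}

A traveling wave $u_n(t)=u(n-ct)$ of \eqref{lattice}, with $c\neq0$, is a $C^2$ solution of
\begin{equation}\label{tw}
c^2u''=\Dd f(u),\qquad \Dd g(x)=g(x+1)-2g(x)+g(x-1).
\end{equation}
In the Hertzian case we may scale $c$ to $1$, and as in \cite{sk} we consider
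\begin{equation}\label{hz}
u''=\Dd u^p,\qquad u\ge0\ \text{ on }\R .
\end{equation}

\subsection{The English-Pego formulation}
Let
\[
I_x=[x-\hf,x+\hf],\qquad Qg(x)=\int_{I_x}g,\qquad \La(x)=(1-|x|)_+ .
\]
Then $Q^2g=\La*g$, and
\begin{equation}\label{dLa}
(\La*g)'(x)=\int_x^{x+1}g-\int_{x-1}^xg,\qquad (\La*g)''=\Dd g .
\end{equation}
With $\hat g(k)=\int g(x)e^{-ikx}dx$ we have $\hat\La(k)=4k^{-2}\sin^2(k/2)$. We also record that
\begin{equation}\label{Theta}
\La*g-g=(\Theta*g)'',\qquad \Theta(x)=\tfrac16(1-|x|)_+^3 .
\end{equation}

By \eqref{dLa}, equation \eqref{tw} means that $c^2u=\La*f(u)+\al+\beta x$ for some $\al,\beta$. If $u$ is bounded then $\beta=0$, and we call $\al$ the \emph{integration constant} of $u$. For \eqref{hz} this gives
\begin{equation}\label{EP}
u=\La*u^p+\al .
\end{equation}
The equation of \cite{ep,sk} has $\al=0$. A supersonic solitary wave on a precompression $\delta_0>0$ has $p\delta_0^{p-1}<1$ and $\al=\delta_0-\delta_0^p>0$.

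\subsection{Some consequences of the English-Pego formulation}
By \eqref{dLa}, a uniformly bounded sequence of solutions of \eqref{EP} has a subsequence converging locally uniformly to a solution. We will often apply this to translates. Below, $B$ is the Beta function.

\begin{lemma}\label{le:bound}
Let $p>1$. Every solution of \eqref{hz} is bounded. If $\al\ge0$, then
\begin{equation}\label{apriori}
p\,\sup u^{p-1}\le \frac{p}{4(p+1)}\,B\Big(\frac1{p+1},\frac12\Big)^2 .
\end{equation}
The right hand side is less than $3$ for $p\le2$.
\end{lemma}

\begin{proof}
Let $J=[x-\frac14,x+\frac14]$. Since $\La\ge\frac12$ on $J-J$, integration over $J$ gives
\[
\tfrac14\int_Ju^p+\hf(\al+\beta x)\le\int_Ju\le\tfrac18\int_Ju^p+C_p .
\]
Hence $\beta=0$ and $\int_Ju^p$ is bounded in $x$. So $u$ is bounded.

Let $\al\ge0$ and $M=\sup u>0$. Passing to a limit of translates, we may assume $u(0)=M$. Put $F(s)=s^{p+1}/(p+1)$. Since $u''\ge-2u^p$, the quantity $u'^2+4F(u)$ does not decrease in the direction in which $u$ increases. Following this direction up to a critical point, or to infinity, we find
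\[
u'^2\le4\big(F(M)-F(u)\big)\quad\text{on }\R .
\]
Let $y''=-2y^p$, $y(0)=M$, $y'(0)=0$, and put $\Phi(s)=\frac12\int_s^M(F(M)-F(r))^{-1/2}dr$. The first positive zero of $y$ is
\[
T=\Phi(0)=\frac{M^{(1-p)/2}}{2\sqrt{p+1}}\,B\Big(\frac1{p+1},\frac12\Big).
\]
On $[-T,T]$ we have $\Phi(u(x))\le|x|=\Phi(y(x))$, so $u\ge y$ there. If $T<1$, then
\[
M\ge\int\La u^p\ge-\int_0^T(1-x)y''dx=M+(1-T)|y'(T)|>M .
\]
Thus $T\ge1$, which is \eqref{apriori}. The bound increases with $p$, and at $p=2$ it equals $\frac16B(\frac13,\frac12)^2<\frac16(4.21)^2<3$.
\end{proof}

Let $\al_*=\max_{s\ge0}(s-s^p)$. For $0\le\al\le\al_*$, let $u_-\le u_+$ be the non-negative roots of $s-s^p=\al$. If $\al<\al_*$, then $pu_-^{p-1}<1<pu_+^{p-1}$. For $\al=0$ the roots are $0$ and $1$.

\begin{lemma}\label{le:range}
Let $p>1$, $\al\ge0$, and let $u\ge0$ solve \eqref{EP}.
\begin{itemize}
\item[(a)] We have $\al\le\al_*$ and $u_-\le\inf u\le u_+$. If $u\not\equiv u_-$, then $\sup u\ge u_+$.
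\item[(b)] If $\inf u=u_+$, then $u\equiv u_+$.
\item[(c)] If $\al<\al_*$, it is impossible that $u<u_+$ on $\R$ and $u(+\infty)=u_+$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\inf u\ge(\inf u)^p+\al$ and $\sup u\le(\sup u)^p+\al$.

In (b), $z=u-u_+\ge0$ satisfies $z=\La*(u^p-u_+^p)\ge\La*z$. By \eqref{Theta}, $\Theta*z$ is concave and bounded, hence constant. So equality holds, and strict convexity of $s^p$ gives $z=0$.

In (c), $z=u_+-u>0$ satisfies $z\ge\La*z$ for large $x$. Then $\Theta*z$ is positive and concave near $+\infty$ and tends to zero, which is absurd.
\end{proof}

\subsection{Some facts and definitions regarding the linearized equation}
Fix $\ell\in(0,1]$, and let $\cv$ be the set of measurable $V$ with $\ell\le V\le3$. We study the continuous solutions, of arbitrary growth, of
\begin{equation}\label{lin}
\phi=\La*(V\phi),\qquad V\in\cv .
\end{equation}
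In statements about \eqref{lin}, constants $C$ depend only on $\ell$. We write $g=g_\phi=V\phi$ and $\psi=\psi_\phi=Qg$. Then $\phi=Q\psi$ and
\begin{equation}\label{der}
\phi'(x)=\psi(x+\hf)-\psi(x-\hf),\qquad \psi'(x)=g(x+\hf)-g(x-\hf)\ \ \text{a.e.}
\end{equation}
The local amplitude of $\phi$ is $A_\phi(x)=\max_{[x-1,x+1]}|\phi|$.

Convergence of solutions will mean that $V_n\to V$ weak-$*$ and $\phi_n\to\phi$ locally uniformly. Then $\phi$ solves \eqref{lin}, and $\psi_{\phi_n}$ and $\phi_n'$ converge locally uniformly as well. Every locally bounded sequence of solutions has a convergent subsequence.

\begin{definition}\label{def:slow}
A solution $\phi$ is \emph{slow} if $\psi$ has exactly one zero in $I_x$ whenever $\phi(x)=0$, and $\phi$ has exactly one zero in $I_y$ whenever $\psi(y)=0$. A \emph{slow plane} for $V$ is a two dimensional space of solutions whose non-zero elements are all slow.
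\end{definition}

\begin{definition}
A solution $\phi$ is \emph{weakly slow} if, possibly after replacing $\phi$ by $-\phi$, there are $x_j,y_j\in[-\infty,\infty]$, $j\in\mathbf Z$, tending to $\pm\infty$ as $j\to\pm\infty$, such that
\begin{gather}
(-1)^j\phi\ge0\ \text{ on }(x_j,x_{j+1}),\qquad(-1)^j\psi\ge0\ \text{ on }(y_j,y_{j+1}),\label{Z1}\\
y_{j-1}\le x_j-\hf\le y_j\le x_j+\hf\le y_{j+1},\label{Z2}\\
x_{j+1}\ge x_j+\tfrac13,\qquad y_{j+1}\ge y_j+\tfrac13 .\label{Z3}
\end{gather}
\end{definition}

Infinite values allow for solutions that have one sign near $+\infty$ or $-\infty$. Condition \eqref{Z2} is symmetric in the two sequences. Both definitions are invariant under translations and reflections.

\begin{lemma}\label{le:zeros}
A slow solution has only simple zeros. It is weakly slow, with the finite $x_j,y_j$ listing the zeros of $\phi,\psi$, and with \eqref{Z2} strict for finite $x_j$. A limit of weakly slow solutions is weakly slow.
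\end{lemma}

\begin{proof}
The relation $|x-y|\le\frac12$ is a bijection between the zeros of $\phi$ and those of $\psi$. It preserves order, since matched pairs $(x,y)$, $(x',y')$ with $x<x'$ and $y'<y$ would give $y'\in I_x$. If $\phi(x)=0$, then $\int_{I_x}\psi=0$, so $\psi(x\pm\frac12)$ are non-zero and of opposite signs. The same holds for $\phi(y\pm\frac12)$ if $\psi(y)=0$. By \eqref{der}, the zeros of $\phi$ are simple, and $\phi,\psi$ are strictly monotone in the same direction near matched zeros. This gives \eqref{Z1} and the strict form of \eqref{Z2}.

If $x_0,x_1$ are finite, then \eqref{Z1} and \eqref{Z2} imply
\begin{equation}\label{lobe}
\phi(x)\le\int_{I_x\cap[y_0,y_1]}\psi\quad\text{on }[x_0,x_1],\qquad
\psi(y)\le3\int_{I_y\cap[x_0,x_1]}\phi\quad\text{on }[y_0,y_1].
\end{equation}
Taking maxima gives $1\le3\min(1,x_1-x_0)\min(1,y_1-y_0)$. The same applies to every $j$, which proves \eqref{Z3}. For the last claim, number the points so that $x_0\le0<x_1$, and take a subsequence along which all $x_j,y_j$ converge in $[-\infty,\infty]$.
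\end{proof}

\begin{lemma}\label{le:harnack}
If $\phi$ is weakly slow, then $A_\phi(y)\le Ce^{C|x-y|}A_\phi(x)$ for all $x,y$.
\end{lemma}

\begin{proof}
By iteration and reflection, it suffices to show that $|\phi|\le1$ on $[-2,0]$ implies $|\phi|\le C$ on $[0,\frac12]$. Let $\Gamma''=g$ and $\Gamma(0)=\Gamma'(0)=0$, so that
\begin{equation}\label{Gam}
\Gamma(x+1)=\phi(x)+2\Gamma(x)-\Gamma(x-1).
\end{equation}
Then $|\Gamma|\le C$ on $[-2,0]$, and hence on $[-2,1]$. Let $h=1/25$. Since $|\Gamma''|\ge\ell|\phi|$ and $\Gamma''$ has the sign of $\phi$, every interval of length $h$ in $[-1,1]$ contains a point where $|\phi|\le C$. By \eqref{Gam}, every interval of length $h$ in $[0,2]$ contains a point where $|\Gamma|\le C$.

Given $z\in[1,\frac32]$, choose such a point in each of the four intervals $z\pm[h,2h]$, $z\pm[3h,4h]$. If $|\Gamma(z)|$ exceeded a large constant, the three consecutive second divided differences of $\Gamma$ at these five points would alternate in sign. Then $\phi$ would change sign twice in an interval of length $8h<\frac13$, contrary to \eqref{Z3}. So $|\Gamma|\le C$ on $[-2,\frac32]$, and \eqref{Gam} finishes the proof.
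\end{proof}

The role of the Wronskian is played by
\[
\Om(\phi,\chi)=\iint_{x<s<y}\La(y-x)\big[g_\phi(x)g_\chi(y)-g_\chi(x)g_\phi(y)\big]dx\,dy .
\]
For two solutions with the same $V$, its derivative in $s$ is $g_\phi(s)\chi(s)-g_\chi(s)\phi(s)=0$. So $\Om$ is independent of $s$, and
\begin{equation}\label{Ombd}
|\Om(\phi,\chi)|\le CA_\phi(s)A_\chi(s)\quad\text{for all }s .
\end{equation}
It is continuous under convergence of solutions.

\begin{lemma}\label{le:wr}
If $\phi,\chi$ span a slow plane, then $\Om(\phi,\chi)\ne0$.
\end{lemma}

\begin{proof}
For $x<0<y$, the number $\La(y-x)$ is the measure of $\{t:t-1<x,\ y<t\}$. Hence
\[
\Om(\phi,\chi)=\int_0^1\Big(\int_{t-1}^0g_\phi\int_0^tg_\chi-\int_{t-1}^0g_\chi\int_0^tg_\phi\Big)dt .
\]
If the integrand vanished at some $t\in(0,1)$, a non-zero $\zeta$ in the plane would satisfy $\int_{t-1}^0g_\zeta=\int_0^tg_\zeta=0$. Then $\psi_\zeta(t-\frac12)=0$, while $\zeta$ has two zeros in $[t-1,t]$. This contradicts slowness, so the integrand has a strict sign.
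\end{proof}

We also need an elementary comparison result.

\begin{lemma}\label{le:comp}
Let $k>0$, and let $Y,Z$ be Lipschitz on $[0,T]$ with $Z\ge0$, $Z(0)=0<Y(0)$, $Y'\ge-kZ$ and $Z'\le kY$. Then $Y(t)\ge Y(0)\cos kt$ as long as $kt\le\pi/2$. If moreover $Y'=-kZ$, then $Z(t)\le Y(0)\sin\min(kt,\pi/2)$ on $[0,T]$.
\end{lemma}

\begin{proof}
While $Y>0$, the ratio $r=Z/Y$ satisfies $r'\le k(1+r^2)$. So $r\le\tan kt$ and $(\log Y)'\ge-k\tan kt$, which gives the first claim. If $Y'=-kZ$, then $Y^2+Z^2$ is non-increasing, and the second claim follows.
\end{proof}

\section{Statement and Proof of the Main Result}

\begin{theorem}\label{th:main}
Let $1<p\le2$ and $0\le\al<\al_*$. Up to translation, the solutions of \eqref{hz} with integration constant $\al$ are exactly the following:
\begin{itemize}
\item the constants $u_-$ and $u_+$;
\item one solitary wave, which is even, has $u'<0$ on $(0,\infty)$ and tends to $u_-$ at $\pm\infty$;
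\item for each $\nu\in(u_-,u_+)$, one periodic wave with minimum $\nu$, which is even and has exactly two critical points per minimal period.
\end{itemize}
\end{theorem}

By Lemma \ref{le:range}, there is only the constant solution for $\al=\al_*$, and no solution for $\al>\al_*$. The solitary wave with $\al=0$ is the one found in \cite{sk}. Theorem \ref{th:main} will follow from a result on general chains, in which $f$ need not be convex.

\begin{theorem}\label{th:fpu}
Let $J$ be a compact interval, $f\in C^1(J)$ and $0<f'\le3c^2$ on $J$. Two solutions $u,v:\R\to J$ of \eqref{tw} with the same integration constant coincide if $(u,u')=(v,v')$ at one point. Every non-constant solution $u:\R\to J$ is of one of three types:
\begin{itemize}
\item it has no critical point, and so is a strictly monotone front;
\item it has exactly one critical point, and is symmetric about it;
\item it is periodic, has exactly two critical points per minimal period, and is symmetric about each.
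\end{itemize}
\end{theorem}

The hypothesis allows subsonic waves, down to $1/\sqrt3$ times the largest sound speed on $J$. The core of the matter is the following Sturm type theorem.

\begin{theorem}\label{th:lin}
Let $V$ be measurable, with $0<\inf V$ and $V\le3$. Every non-zero solution of $\phi=\La*(V\phi)$ of at most polynomial growth is slow. In particular its zeros are simple, and the solutions of at most polynomial growth form a space of dimension at most two.
\end{theorem}

One part of the classification holds for all exponents.

\begin{theorem}\label{th:allp}
Let $p>1$ and $0\le\al<\al_*$. Up to translation, \eqref{EP} has at most one non-constant solution with $\inf u=u_-$. After a translation it is even, has $u'<0$ on $(0,\infty)$ and tends to $u_-$ at $\pm\infty$.
\end{theorem}

For example, suppose that $u''=\Dd[u]_+^p$, $u\not\equiv0$ and $u(+\infty)=0$. Then $\al=\beta=0$, so $u\ge0$ and Theorem \ref{th:allp} applies. Thus a wave entering a chain at rest can leave behind neither a shocked state nor an oscillatory tail.

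The strategy for Theorem \ref{th:lin} is to show that slowness is both a closed and an open property of non-zero solutions. Closedness is the main difficulty, and it is where the number $3$ matters. One continuation argument then shows that a slow plane contains all polynomially bounded solutions, and a second one shows that a slow plane always exists.

\subsection{Slowness is a closed property}
Throughout this subsection $\phi$ is weakly slow. Put $w(t)=\psi(t-\frac12)$ and $t_j=y_j+\frac12$. Then
\[
w(t)=\int_{t-1}^tg,\qquad\phi(x)=\int_x^{x+1}w,\qquad(-1)^jw\ge0\ \text{ on }(t_j,t_{j+1}).
\]
We will use \eqref{Z2} repeatedly, in the form
\begin{equation}\label{order}
x_j\le t_j\le x_{j+1},\qquad t_j\le x_j+1\le t_{j+1}.
\end{equation}

\begin{lemma}\label{le:one}
Let $x_0,x_1$ be finite, $a\in[x_0,x_1]$, $b\in[x_1,t_1]$ and $b\le a+1$. Suppose that $G(t)=\int_a^tg$ vanishes at $b$. Let $S>0$ and $0\le\mu\le0.06\,S$ satisfy
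\[
w\le G+\mu\ \text{ on }[a,b],\qquad\mu+\int_a^bG+\int_b^{a+1}w\le S .
\]
Then $\int_a^bG\le0.94\,(b-a)S$.
\end{lemma}

\begin{proof}
The function $G$ is non-decreasing on $[a,x_1]$ and on $[x_2,x_3]$. It is non-increasing on $[x_1,x_2]$, which contains $b$. Thus $0\le G\le G(x_1)$ on $[a,b]$ and $G\le0$ on $[b,x_2]$. We have $w(1+t)=G(1+t)-G(t)$. Splitting $\int_x^{x+1}w$ at $b$ and $a+1$ gives
\begin{equation}\label{phiS}
\phi(x)\le S-\int_a^xG+\int_a^xw(1+t)\,dt,\qquad x\in[a,x_1].
\end{equation}
Below we bound $G(a+t)$ on $[0,x_1-a]$ by a non-decreasing function of $t\in[0,1]$. Such a bound persists on $[0,b-a]$. So the mean of $G$ over $[a,b]$ is at most the mean of the bound over $[0,1]$.

\smallskip
\noindent{\bf Case I: $G(1+x_1)\le0$.}
Since $1+x_1\le t_2\le x_3$, we have $G\le0$ on $[b,1+x_1]$. So $w(1+t)\le-G(t)$ on $[a,x_1]$, and \eqref{phiS} gives $\phi\le Y:=S-2\int_a^xG$ there. Lemma \ref{le:comp}, with $k=\sqrt6$ and $Z=2G/\sqrt6$, yields
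\[
G(a+t)\le\tfrac{\sqrt6}2\,S\sin\min(\sqrt6\,t,\pi/2).
\]
The mean of this bound over $[0,1]$ is $(\frac12+\frac{\sqrt6}2-\frac\pi4)S<0.94\,S$.

\smallskip
\noindent{\bf Case II: $G(1+x_1)>0$.}
Now $x_2<1+x_1$. We may assume $G(x_1)>0.94\,S$, since otherwise there is nothing to prove.

We claim that $G(1+t)\ge0$ for $t\in[x_1,b]$. If $1+t\le t_2$, this follows from the monotonicity of $G$ on $[x_2,x_3]$. Otherwise $1+t\in[t_2,t_3]$, so $w(1+t)\ge0$ and $G(1+t)\ge G(t)\ge0$. Consequently
\[
\phi'(t)=w(1+t)-w(t)\ge-2G(t)-\mu\quad\text{on }[x_1,b].
\]
Apply Lemma \ref{le:comp} on $[x_1,b]$, with $k=\sqrt6$, $Y=2G+\mu$ and $Z=-\sqrt6\,\phi$. Let $\sigma=b-x_1$. If $\sqrt6\,\sigma\le\frac32$, then $\mu=Y(b)\ge2G(x_1)\cos\frac32>0.13\,S$, which is false. Hence $\sigma^2>\frac38$.

Next, $w(1+t)\le0$ for $t\in[a,x_1]$. Indeed, either $1+t\in[t_1,t_2]$, or $1+t\in[b,x_2]$ and $G(1+t)\le0\le G(t)$. By \eqref{phiS}, $\phi\le S$ on $[a,x_1]$. Since $x_1-a\le1-\sigma$, we get $G(a+t)\le3S\min(t,1-\sigma)$. The mean of this bound over $[0,1]$ is $\frac32(1-\sigma^2)S<\frac{15}{16}S<0.94\,S$.
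\end{proof}

\begin{lemma}\label{le:key}
Let $\phi\not\equiv0$. If $\psi(y)=0$, then $I_y$ contains at most one $x_j$. If $\phi(x)=0$, then $I_x$ contains at most one $y_j$.
\end{lemma}

\begin{proof}
By renumbering and changing the sign of $\phi$, it suffices to consider the indices $0$ and $1$, with $x_0,x_1$ finite.

\smallskip
\noindent{\bf Step 1: $\phi$ does not vanish identically on $[x_0,x_1]$.}
Otherwise $g\le0$ on $[x_{-1},x_2]\supset[t_0-1,t_1]$. Since $w\ge0$ on $[t_0,t_1]$, we get $w=0$ there, and $g=0$ on $[t_0-1,t_1]\supset[x_0,x_0+1]$. Then $w\le0$ on $[t_{-1},t_2]$, and $\phi(x_0)=0$ forces $w=0$ on $[x_0,x_0+1]$. As $w'(t)=g(t)-g(t-1)$, we conclude that $A_\phi(x_0)=0$. This contradicts Lemma \ref{le:harnack}.

\smallskip
\noindent{\bf Step 2: the first claim.}
Suppose, after a translation, that $w(1)=0$ and $0\le x_0<x_1\le1$. By \eqref{order}, $x_{-1}\le0$ and $t_0\le1\le t_1\le x_2$. The function $G(t)=\int_0^tg$ vanishes at $0$ and $1$. By its monotonicity properties it also vanishes at some $a\in[x_0,x_1]$, and
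\[
G\ge0\ \text{ on }[x_{-1},0]\cup[a,1],\qquad G\le0\ \text{ on }[0,a]\cup[1,x_2].
\]
For $t\in[a,1]$ we have $w(t)\le G(t)$. Indeed, $w(t)\le0$ if $t\le t_0$, and otherwise $t-1\in[x_{-1},0]$. For $t\in[0,a]$ we have $w(1+t)\le|G(t)|$. Indeed, $w(1+t)\le0$ if $1+t\ge t_1$, and otherwise $1+t\in[1,x_2]$.

So Lemma \ref{le:one} applies with $b=1$, $\mu=0$ and $S=\int_0^1|G|$, which is positive by Step 1. It gives $\int_a^1|G|\le0.94(1-a)S$. The same argument for $\phi(1-x)$ gives $\int_0^a|G|\le0.94\,aS$. Adding, we reach the contradiction $S\le0.94\,S$.

\smallskip
\noindent{\bf Step 3: the second claim.}
Suppose that $\phi(0)=0$ and $0\le t_0<t_1\le1$. Then $-1\le x_0\le0\le x_1\le1$. Put
\[
N=\int_{t_0}^{t_1}w,\qquad M_-=\int_{x_0}^0g,\qquad M_+=\int_0^{x_1}g .
\]
By Step 1 and \eqref{lobe}, $N>0$. We first show that
\begin{equation}\label{Mpm}
M_\pm\ge0.06\,N .
\end{equation}
Take $b=t_1$, $a=t_1-1\in[x_0,0]$, $G(t)=\int_a^tg$ and $\mu=\int_{x_0}^ag\le M_-$. Then $G(b)=w(t_1)=0$. On $[a,t_0]$ we have $w\le0\le G$. For $t\in[t_0,b]$ we have $t-1\in[x_{-1},a]$, so $G(t-1)\ge G(x_0)=-\mu$. Hence $w\le G+\mu$ on $[a,b]$, and $S:=\mu+\int_a^bG\ge N$. If $\mu<0.06\,S$, Lemma \ref{le:one} gives $S<S$. This proves \eqref{Mpm} for $M_-$, and reflection proves it for $M_+$.

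Now let $P(t)=\int_0^tw$, so that $P(1)=0$. There is $\xi\in[t_0,t_1]$ with $P\le0$ on $[0,\xi]$ and $P\ge0$ on $[\xi,1]$, and $|P|\le N$ on $[0,1]$. Write $P_\pm=\max(\pm P,0)$. Since $w\le0$ on $[1,1+x_1]$ and on $[x_0,0]$,
\begin{equation}\label{phiP}
\phi(x)\le P_-(x)\ \text{ on }[0,x_1],\qquad\phi(x)\le P_+(1+x)\ \text{ on }[x_0,0].
\end{equation}
Together with \eqref{lobe}, this gives
\[
w(t)\le Y(t):=3\int_0^tP_-+3\int_t^1P_+
\]
on $[t_0,t_1]$. The inequality is trivial on the rest of $[0,1]$. Thus $Y'=-3P$ and $P'\le Y$. Moreover
\[
0<\max Y=Y(\xi)=Y(0)+Y(1)\le3N .
\]
Suppose that $\frac19\le\xi\le\frac89$. As $\frac{8\sqrt3}9<\frac\pi2$, Lemma \ref{le:comp} applies on both sides of $\xi$, with $k=\sqrt3$ and $Z=\sqrt3|P|$. Using concavity in $\xi$, we obtain
\[
1\ge\cos(\sqrt3\,\xi)+\cos(\sqrt3(1-\xi))\ge\cos\tfrac{\sqrt3}9+\cos\tfrac{8\sqrt3}9>0.98+0.03,
\]
which is false. So, after a reflection, $\xi<\frac19$. On $[0,\xi]$ we have $P_-(t)\le3N(\xi-t)$. By \eqref{phiP}, $M_+\le\frac92\xi^2N<N/18$, contradicting \eqref{Mpm}.
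\end{proof}

\begin{proposition}\label{pr:closed}
A non-zero weakly slow solution is slow.
\end{proposition}

\begin{proof}
We first check that neither $\phi$ nor $w$ vanishes on an interval of length one.

Suppose $\phi=0$ on $[0,1]$. Then $w(1)=0$, $w(2)=w(1)+\phi'(1)=0$, and $w(t)=\int_1^tg$ on $[1,2]$. By Lemma \ref{le:key}, $g$ changes sign at most once in $[1,2]$, so $w$ has one sign there. Since $\int_1^2w=\phi(1)=0$, both $w$ and $g$ vanish on $[1,2]$. So $A_\phi(1)=0$, contrary to Lemma \ref{le:harnack}.

Suppose $w=0$ on $[0,1]$. Then $\phi(0)=0$ and $g(t)=g(t-1)$ a.e. on $[0,1]$. So $\ell|\phi(t)|\le3|\phi(t-1)|$ there, and $\phi(1)=0$. By Lemma \ref{le:key}, $w$ changes sign at most once in $[1,2]$, so $\phi(t)=\int_1^{1+t}w$ has one sign on $[0,1]$. Since $w(1)=0$, it vanishes there, which we have just excluded.

It follows that if $\phi(x)=0$, then $I_x$ contains exactly one $y_j$, and this point is interior. The same holds with the roles of $\phi$ and $\psi$ exchanged. Let $\phi(x)=0$ and $y_j\in I_x$. For $s$ between $x$ and $x_j$ we have $y_{j-1}<s-\frac12<y_j<s+\frac12<y_{j+1}$, because this holds at both ends. By \eqref{der},
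\[
(-1)^j\phi'(s)=|\psi(s+\hf)|+|\psi(s-\hf)| .
\]
If $x\ne x_j$, this forces $\psi(x_j+\frac12)=0$. That is impossible, since $x_j$ is an endpoint of $I_{x_j+1/2}$. So the zeros of $\phi$ are exactly the finite $x_j$. The second identity in \eqref{der} shows in the same way that the zeros of $\psi$ are exactly the finite $y_j$. Hence $\phi$ is slow.
\end{proof}

For a slow plane $\Pi$ and any $x$, the map $\chi\mapsto(\chi(x),\chi'(x))$ is an isomorphism from $\Pi$ to $\R^2$. We call the preimage of the standard basis the \emph{basis normalized at $x$}.

\begin{corollary}\label{co:comp}
\begin{itemize}
\item[(a)] The pairs $(V,\phi)$ with $\phi$ slow and $A_\phi(0)=1$ form a sequentially compact set.
\item[(b)] For slow $\phi$, we have $C^{-1}A_\phi\le|(\phi,\phi')|\le CA_\phi$ on $\R$.
\item[(c)] The set of $V\in\cv$ having a slow plane is weak-$*$ sequentially closed. Every normalized basis of a slow plane satisfies $C^{-1}\le|\Om(\chi_1,\chi_2)|\le C$.
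\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from Lemmas \ref{le:zeros} and \ref{le:harnack} and Proposition \ref{pr:closed}. Part (b) follows from (a), the simplicity of zeros and translation invariance. In (c), a sequence of bases normalized at $0$ has a convergent subsequence by (a) and (b). Each non-trivial combination of the two limits is non-zero and weakly slow, hence slow. So the limits span a slow plane, and Lemma \ref{le:wr} gives the bounds.
\end{proof}

\subsection{Slowness is an open property}

\begin{lemma}\label{le:open}
There is $\ve=\ve(\ell)>0$ with the following property. Let $\chi,\phi$ be solutions, for possibly different coefficients in $\cv$. If $\chi$ is slow and
\[
|\phi-\chi|+|\psi_\phi-\psi_\chi|\le\ve A_\chi\quad\text{on }\R,
\]
then $\phi$ is slow.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\chi_n,\phi_n$ with $\ve_n\to0$. Translate and normalize so that $A_{\chi_n}(0)=1$ and $\phi_n$ violates Definition \ref{def:slow} at the point $0$. Along a subsequence, $\chi_n$ converges to a slow $\chi$. Then $\phi_n\to\chi$ and $\psi_{\phi_n}\to\psi_\chi$ locally uniformly.

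Let $x_j,y_j$ be the zeros of $\chi,\psi_\chi$. The values $\psi_\chi(x_j\pm\frac12)$ are non-zero and of opposite signs, and so are $\chi(y_j\pm\frac12)$. By \eqref{der}, for large $n$ the functions $\phi_n$ and $\psi_{\phi_n}$ are strictly monotone in fixed neighborhoods of $x_j$ and $y_j$, respectively. So on bounded sets they have exactly one zero near each of these points, and no others. Since \eqref{Z2} is strict for $\chi$, Definition \ref{def:slow} holds for $\phi_n$ at $0$, a contradiction.
\end{proof}

\subsection{A slow plane contains all polynomially bounded solutions}

\begin{proposition}\label{pr:liou}
If $V\in\cv$ has a slow plane $\Pi$, then every solution $\phi$ of \eqref{lin} of at most polynomial growth belongs to $\Pi$.
\end{proposition}

\begin{proof}
The projection
\[
\cp\phi=\frac{\Om(\phi,\chi_2)\chi_1-\Om(\phi,\chi_1)\chi_2}{\Om(\chi_1,\chi_2)}
\]
onto $\Pi$ is defined on all solutions and does not depend on the basis $\chi_1,\chi_2$. Using the basis normalized at $x$, \eqref{Ombd} and Corollary \ref{co:comp}, we get $A_{\cp\phi}(x)\le CA_\phi(x)$. So $\zeta=\phi-\cp\phi$ grows at most polynomially. Since $\cp\zeta=0$,
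\begin{equation}\label{transv}
\Om(\zeta,\chi)=0,\qquad A_\chi\le CA_{\chi+t\zeta}\qquad\text{for all }\chi\in\Pi,\ t\in\R .
\end{equation}
Suppose $\zeta\not\equiv0$, say $A_\zeta(0)>0$. We first pass to a limit in which $\zeta$ is dominated by a slow solution.

Let $T_x$ be the matrix sending $(\chi,\chi')(0)$ to $(\chi,\chi')(x)$ for $\chi\in\Pi$. Corollary \ref{co:comp}(c) gives $|\det T_x|\ge C^{-1}$, and hence $\|T_x\|\ge C^{-1}$. For each integer $n\geq1$, some unit vector makes an angle at most $\pi/4$ with the most expanded direction of $T_n$ and with that of $T_{-n}$. Hence there is $\chi_n\in\Pi$ with $A_{\chi_n}(0)=1$ and $A_{\chi_n}(\pm n)\ge C^{-1}$.

Let $s_n$ maximize $e^{-|x|/\sqrt n}A_\zeta(x)/A_{\chi_n}(x)$ over $[-n,n]$. Comparing with $x=0$ and using Lemma \ref{le:harnack}, we find
\[
A_\zeta(0)\le Ce^{C(n-|s_n|)}e^{-|s_n|/\sqrt n}\max_{[-n,n]}A_\zeta .
\]
Polynomial growth therefore forces $n-|s_n|\to\infty$. For $|y|\le n-|s_n|$, maximality gives
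\[
\frac{A_\zeta(s_n+y)}{A_\zeta(s_n)}\le e^{|y|/\sqrt n}\,\frac{A_{\chi_n}(s_n+y)}{A_{\chi_n}(s_n)} .
\]
Translate by $s_n$, and divide $\zeta$ and $\chi_n$ by their amplitudes at $s_n$. Along a subsequence we obtain solutions $\tilde\zeta,\tilde\chi$ for a common coefficient in $\cv$. Here $\tilde\chi$ is slow, $A_{\tilde\zeta}(0)=1$, and by \eqref{transv},
\[
\Om(\tilde\zeta,\tilde\chi)=0,\qquad A_{\tilde\zeta}\le A_{\tilde\chi}\le CA_{\tilde\chi+t\tilde\zeta}\quad\text{for all }t .
\]
In particular $\tilde\zeta,\tilde\chi$ are linearly independent.

Since $|\tilde\zeta|+|\psi_{\tilde\zeta}|\le4A_{\tilde\zeta}$, Lemma \ref{le:open} shows that if $\tilde\chi+t\tilde\zeta$ is slow, then so is $\tilde\chi+t'\tilde\zeta$ for $|t'-t|\le\ve/(4C)$. So $\tilde\chi+t\tilde\zeta$ is slow for every $t$. Dividing by $t$ and letting $t\to\infty$, we see from Proposition \ref{pr:closed} that $\tilde\zeta$ is slow too. Thus $\tilde\zeta,\tilde\chi$ span a slow plane on which $\Om$ vanishes. This contradicts Lemma \ref{le:wr}.
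\end{proof}

\subsection{Constructing a slow plane: proof of Theorem \ref{th:lin}}
By Proposition \ref{pr:liou}, it remains to show that every $V\in\cv$ has a slow plane. For the constant $V_0=\pi^2/4\in\cv$, the span $\Pi_0$ of $\cos\pi x$ and $\sin\pi x$ is one. By Corollary \ref{co:comp}(c), we may assume that $W=V-V_0$ has compact support. Let $V_s=V_0+sW$ for $0\le s\le1$.

The only real zeros of $1-V_0\hat\La$ are $\pm\pi$, and they are simple. So
\[
\frac{\hat\La(k)}{1-V_0\hat\La(k)}=\frac\gamma{k^2-\pi^2}+\hat r(k),
\]
where $\gamma$ is a constant and $\hat r$ is smooth and integrable. The function $K(x)=r(x)-\frac\gamma{2\pi}\sin(\pi|x|)$ is bounded and uniformly continuous, and $K-V_0\La*K=\La$. The operator $\phi\mapsto K*(W\phi)$ is compact on the space $C_b(\R)$ of bounded continuous functions, because the translates $K(\cdot-y)$, $y\in\operatorname{supp}W$, form a compact set. By the Fredholm alternative,
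\[
X_s=\{\phi\in C_b(\R):\ \phi-sK*(W\phi)\in\Pi_0\}
\]
has dimension at least two. Its elements solve \eqref{lin} with coefficient $V_s$.

Call $s$ good if $V_s$ has a slow plane. The good set contains $0$ and is closed. Suppose that a good $s$ is the limit of values $s_n$ that are not good. Each $X_{s_n}$ contains some $\phi_n$ with $\|\phi_n\|_\infty=1$ which is not slow. By compactness, a subsequence converges uniformly on $\R$ to a non-zero $\chi\in X_s$, and $\psi_{\phi_n}\to\psi_\chi$ uniformly as well.

By Proposition \ref{pr:liou}, $X_s$ is the slow plane of $V_s$. So $\chi$ is slow, and $\Om(\chi,\chi_1)\neq0$ for some bounded solution $\chi_1$. By \eqref{Ombd}, $\inf A_\chi>0$. Lemma \ref{le:open} now shows that $\phi_n$ is slow for large $n$, a contradiction. Hence the good set is also open, and $s=1$ is good. Theorem \ref{th:lin} is proved.

\subsection{The phase plane: proof of Theorem \ref{th:fpu}}
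The bounded function $\phi=u-v$ solves \eqref{lin} with
\[
V=c^{-2}\int_0^1f'(v+s(u-v))\,ds,\qquad 0<\inf V,\quad V\le3 .
\]
If it has a double zero, it vanishes by Theorem \ref{th:lin}. If $u'(a)=0$, we may take $v(x)=u(2a-x)$. So $u$ is symmetric about each of its critical points.

If $a<b$ are two critical points, then $2(b-a)$ is a period. A non-constant continuous function cannot have arbitrarily small periods, so we can choose $a,b$ consecutive. Then $u$ is strictly monotone on $[a,b]$, and reflection gives the third type. Theorem \ref{th:fpu} is proved.

\subsection{The solitary wave: proof of Theorem \ref{th:allp}}\label{sec:sol}
Put $z=u-u_-\ge0$ and $h(z)=(u_-+z)^p-u_-^p$. Then $z=\La*h(z)$, where $h$ is increasing and strictly convex, $h(0)=0$ and $h'(0)<1$. By Lemma \ref{le:bound}, these solutions are uniformly bounded.

\subsubsection{Decay at infinity}
By \eqref{dLa}, the first integral
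\[
H[z]=\int_0^{z(s)}h(r)\,dr-\iint_{x<s<y<x+1}h(z(x))\,h(z(y))\,dx\,dy
\]
has zero derivative in $s$. It is continuous under locally uniform convergence. We use two observations.

(i) A solution that vanishes at one point vanishes identically. Hence, if $z_n$ are solutions and $z_n(s_n)\to0$, then $z_n(\cdot+s_n)\to0$ locally uniformly and $H[z_n]\to0$.

(ii) If $z\ge z(s)=\nu>0$ on $[s-1,s+1]$, then $H[z]<0$. Indeed, bound one factor in the double integral below by $h(\nu)$, then the other, and average. This shows that the double integral is at least $\frac12h(\nu)(\La*h(z))(s)=\frac12\nu h(\nu)>\int_0^\nu h$.

If $\inf z=0$, then $H[z]=0$ by (i). Conversely, let $H[z]=0$ and $z\not\equiv0$. We claim that $z(\pm\infty)=0$. If $\liminf_{x\to\infty}z>0$, a limit of translates attains a positive global minimum, contrary to (ii). So this lower limit is zero. If the upper limit is positive, choose $b_n\to\infty$ with $\inf_nz(b_n)>0$, and let $s_n$ minimize $z$ on $[b_1,b_n]$. Then $z(s_n)\to0$. By (i), $s_n$ is eventually at distance greater than one from both endpoints, again contradicting (ii). The same argument applies at $-\infty$.

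\subsubsection{Uniqueness and shape}
Here we combine the sliding method \cite{bn} with the classical fact that a log-concave kernel preserves a single change of sign \cite{karlin}. Let $\cc$ be the set of bounded measurable functions that are $\le0$ to the left, and $\ge0$ to the right, of some $\xi\in[-\infty,\infty]$. It is closed under bounded pointwise limits. It is invariant under $Q$, since $Qg$ is non-decreasing on $I_\xi$.

\smallskip
\noindent{\bf Claim:} Let $V>0$ be bounded, and let $0\not\equiv\phi\in\cc$ solve $\phi=\La*(V\phi)$. Then $\phi$ has at most one zero, which is simple.

\smallskip
Any zero other than $\xi$ is double, so it suffices to exclude $\phi(x)=\phi'(x)=0$. At such a point, $V\phi$ is orthogonal on $(x-1,x+1)$ to $\La(y-x)-\lambda\operatorname{sgn}(y-x)$ for every $\lambda$. If $|\xi-x|<1$, one of the values $\lambda=\pm\La(\xi-x)$ makes this function change sign exactly at $\xi$. Otherwise take $\lambda=0$. In both cases $\phi=0$ on $[x-1,x+1]$, and iteration gives $\phi\equiv0$. This proves the Claim.

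Let $z_1,z_2$ be positive solutions vanishing at $\pm\infty$. Then $\phi_s=z_2(\cdot-s)-z_1$ solves $\phi_s=\La*(V_s\phi_s)$ with a bounded $V_s>0$. There are $\theta<1$ and $R\ge1$ such that $V_s\le\theta$ outside $[-R,R]\cup[s-R,s+R]$. We have a maximum principle: if $V_s\le\theta$ on a half-line and $\phi_s$ has one sign on the adjacent unit interval, it has that sign on the half-line. Indeed, the supremum there of the part with the wrong sign is at most $\theta$ times itself.

For large $s$, we have $\phi_s<0$ on $[-R,R]$ and $\phi_s>0$ on $[s-R,s+R]$. So $\phi_s\le0$ to the left of $D=(R,s-R)$, and $\phi_s\ge0$ to the right. On bounded functions $\phi$ equal to $\phi_s$ outside $D$, consider the map that replaces the values on $D$ by those of $\La*(V_s\phi)$. It is a contraction with fixed point $\phi_s$, and it preserves $\cc$. Iterating from the function that vanishes on $D$, we get $\phi_s\in\cc$.

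The set of $s$ with $\phi_s\in\cc$ is closed. Any point of it with $\phi_s\not\equiv0$ is interior, since by the Claim the sign pattern persists on a large interval, and the maximum principle controls the tails. But $\phi_s\notin\cc$ for very negative $s$, because $\phi_s(s)>0>\phi_s(0)$. Hence $\phi_s\equiv0$ for some $s$, which is uniqueness.

Taking $z_2(x)=z_1(-x)$ shows that a translate of $z_1$ is even. Taking $z_2=z_1$, we have $\phi_s\not\equiv0$, and so $\phi_s\in\cc$, for all $s>0$. Therefore $-z_1'=\lim_{s\downarrow0}\phi_s/s\in\cc$. By the Claim, $z_1'$ vanishes only at the center of symmetry. Theorem \ref{th:allp} is proved.

\subsection{The periodic waves: proof of Theorem \ref{th:main}}
Let $u$ be a non-constant solution and $\nu=\inf u$. By Lemma \ref{le:range}, $u_-\le\nu<u_+$. The case $\nu=u_-$ is covered by Theorem \ref{th:allp}.

Let $\nu>u_-$. By Lemma \ref{le:bound}, Theorem \ref{th:fpu} applies with $J=[\nu,(3/p)^{1/(p-1)}]$. If $u$ is not periodic, it has limits at $\pm\infty$. These are constant solutions, so both equal $u_+$. Then $u$ has a single critical point and $u<u_+$, which Lemma \ref{le:range}(c) excludes. So $u$ is periodic, of the stated form. It is unique up to translation, since it passes through the point $(\nu,0)$ of the phase plane.

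It remains to prove existence. Let $E\subset(u_-,u_+)$ be the set of minima of non-constant periodic solutions. It is relatively closed, by compactness and the previous paragraph. On positive, even, continuous $1$-periodic functions $U$, and for $T>0$, define
\[
\cf(U,T)(\xi)=U(\xi)-\al-\int T\La(T\eta)\,U^p(\xi-\eta)\,d\eta .
\]
Zeros of $\cf$ correspond to solutions $u(x)=U(x/T)$. The kernel is a $C^1$ function of $T$ with values in $L^1$. So $\cf_U,\cf_T,\cf_{UT}$ are continuous, and $\cf_U$ is a compact perturbation of the identity.

\emph{$E$ is non-empty.} At $U=u_+$, the operator $\cf_U$ multiplies $\cos2\pi n\xi$ by $1-pu_+^{p-1}\hat\La(2\pi n/T)$. For $n=1$ this has a simple zero at some $T_0>1$. The other multipliers are non-zero at $T_0$, since $pu_+^{p-1}>1$ and $|\sin n\theta|<n\sin\theta$ for $n\ge2$, $0<\theta<\pi$. Thus the kernel of $\cf_U$ is spanned by $\cos2\pi\xi$, and its range has codimension one and does not contain $\cf_{UT}\cos2\pi\xi$. Under these conditions the Crandall-Rabinowitz theorem \cite{cr} gives solutions $U=u_++s\cos2\pi\xi+o(s)$ for small $s$.

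\emph{$E$ is open.} Let $(U,T)$ be a non-constant solution with its minimum at $0$. The derivative of $(U,T)\mapsto(\cf(U,T),U(0))$ is Fredholm of index zero. Let $(\dot U,\dot T)$ be in its kernel, and put $V=pu^{p-1}$. In the variable $x=T\xi$,
\[
-T\cf_T=\int y\La(y)(Vu')(x-y)\,dy=xu'-\La*(Vxu').
\]
Therefore $\phi(x)=\dot U(x/T)-(\dot T/T)\,xu'(x)$ solves \eqref{lin}. It is even, vanishes at $0$ and grows at most linearly. By Theorem \ref{th:lin}, $\phi\equiv0$. Since $xu'$ is unbounded, $\dot T=0$ and $\dot U=0$. The inverse function theorem now gives nearby solutions with any nearby value of $U(0)$. By Theorem \ref{th:fpu}, the critical point $0$ is still their global minimum.

Hence $E=(u_-,u_+)$. Finally, take periodic solutions with minima tending to $u_-$, translated so that their maxima are at $0$. A subsequence converges to a solution with $u(0)\ge u_+$, by Lemma \ref{le:range}(a). By (i) of Section \ref{sec:sol}, $H[u-u_-]=0$, so $u(\pm\infty)=u_-$. This is the solitary wave, and Theorem \ref{th:main} is proved.

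\section{Multi-crested waves outside the range of the main theorem}

We close by checking that the restrictions on $p$, $\al$ and $f'/c^2$ cannot simply be dropped. Mixed-mode wave trains near resonances of FPU chains were found by Guo, Lamb and Rink \cite{glr}. We include a short derivation for power laws, by a two-parameter bifurcation argument as in \cite{eew}. Let $\theta_0=\arccos\frac14$ and $\lambda_0=256\,\theta_0^2/15\in(29,30)$.

\begin{proposition}
Equation \eqref{EP} has a positive periodic solution with crests of different heights in each of the following cases:
\begin{itemize}
\item[(a)] $\al=0$, for some exponents $p$ arbitrarily close to $\lambda_0$;
\item[(b)] any given $p\in(1,\lambda_0)$, for some $\al<0$, and with $p\sup u^{p-1}<30$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $u(x)=\bar u\,(1+Z(2\theta x))$, $\al=\bar u-\bar u^p$ and $\lambda=p\bar u^{p-1}$, with $Z$ continuous, even and $2\pi$-periodic. Then \eqref{EP} reads
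\[
Z(\xi)=\frac\lambda p\int\La(y)\big[(1+Z(\xi-2\theta y))^p-1\big]dy .
\]
The parameters are $(\lambda,\theta)$. In (a) we set $\bar u=1$ and $p=\lambda$. In (b) we fix $p$, so that $\bar u>1$ for $\lambda$ near $\lambda_0$.

The linearization at $Z=0$ multiplies $\cos n\xi$ by $d_n=1-\lambda\sin^2(n\theta)/(n\theta)^2$, with $d_0=1-\lambda$. For $n=1,2,3,4$, the ratio $\sin n\theta_0/\sin\theta_0$ equals $1,\frac12,-\frac34,-\frac78$. Also $\frac14\sin\theta_0>\frac15$. So at $(\lambda_0,\theta_0)$ exactly $d_2$ and $d_3$ vanish. Their Jacobian with respect to $(\lambda,\theta)$ is non-zero there, since $2\cot2\theta_0<0<3\cot3\theta_0$.

Lyapunov-Schmidt reduction gives two equations $R_2=R_3=0$ for the amplitudes $s_2,s_3$ of these modes. The $R_n$ and their derivatives in $s_2,s_3$ are $C^1$ in all variables. The subspaces of $\pi$-periodic and of $2\pi/3$-periodic functions are invariant, so $R_n=0$ when $s_n=0$. Thus $R_n=s_n\tilde R_n$, where $\tilde R_n$ is $C^1$ and equals $d_n$ at $s_2=s_3=0$. The implicit function theorem solves $\tilde R_2=\tilde R_3=0$ for $(\lambda,\theta)$ when $s_2=s_3=s$ is small. This gives $Z=s(\cos2\xi+\cos3\xi)+o(s)$.

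The function $\cos2\xi+\cos3\xi$ takes the values $2,-1,\frac12,0$ at $0,\frac\pi2,\frac{2\pi}3,\pi$, and is less than $2$ on $[\frac\pi2,\pi]$. So for small $s>0$, the function $Z$ has a local maximum in $(\frac\pi2,\pi)$ that is lower than $Z(0)$.
\end{proof}

The best constant in place of $3$ in Theorem \ref{th:fpu} therefore lies between $3$ and $\lambda_0$. We have not determined it, nor the largest exponent for which Theorem \ref{th:main} holds. In particular, for $p=3$ our classification covers only the solutions of Theorem \ref{th:allp} and those satisfying the hypothesis of Theorem \ref{th:fpu}. Waves in which neighboring beads lose contact, such as those of \cite{james}, are also not classified here.

\end{document}
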